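\documentclass[aps,prb,onecolumn,floatfix]{revtex4}
\usepackage{amsmath,amssymb}

\newcommand{\Simp}{S_{\rm imp}}
\newcommand{\Cimp}{C_{\rm imp}}
\newcommand{\chil}{\chi_{\rm loc}}
\newcommand{\ZZ}{{\cal Z}}
\newcommand{\GG}{{\cal G}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title{Divergent Impurity Entropy at the Sub-Ohmic Quantum Phase Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the low-temperature thermodynamics of the spin-boson model near its quantum critical point, for all bath exponents $0<s<1/2$ and any tunneling amplitude.
The critical point has no finite residual entropy: the impurity entropy grows as $\frac{1-2s}{4}\ln(1/T)$, although the impurity has only two states.
The impurity specific heat tends to the negative constant $-\frac{1-2s}{4}$, and the local susceptibility diverges as $T^{-1/2}$.
These laws follow from an explicit scaling form which holds, with power-law errors, in the quantum-critical region and throughout the crossover to the delocalized phase.
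The derivation is rigorous and needs no small microscopic parameter.
It uses a finite-range renormalization group controlled by correlation inequalities.
\end{abstract}

\maketitle

\section{Introduction}

The entropy which an impurity adds to its host is a standard measure of its active degrees of freedom.
At an intermediate-coupling fixed point it usually tends to a universal constant $\ln g$, with $g$ not necessarily an integer \cite{AL}.
For a conformally invariant one-dimensional host it can only decrease upon cooling \cite{FK}.

Vojta's review of impurity quantum phase transitions \cite{vojta} applies this picture to baths with power-law spectra.
It notes that monotonicity may then fail, and retains a finite universal entropy as a characteristic of the critical point.
For the spin-boson model \cite{leggett} with bath exponent $s=0.8$, the numerical renormalization group (NRG) indeed gives a value near $0.6$ \cite{bulla}.
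For $s<1/2$ the review reports an interacting fixed point with $\chil\propto T^{-s}$ and a failure of the quantum--classical mapping.

The claim for $s<1/2$ was later withdrawn \cite{erratum}.
Several numerical methods give mean-field exponents \cite{winter,alvermann,guo,massflow}, although a dissenting analysis exists \cite{kirchner}.
Mathematical work has established that a transition takes place \cite{spohn,betz}, but does not address its thermodynamics.

In this paper we obtain the critical thermodynamics for the whole range $0<s<1/2$.
At the critical coupling we prove
\begin{equation}
\Simp(T)=\frac{1-2s}{4}\,\ln\frac{T_0}{T}+{\cal O}(T^\kappa),\qquad
\Cimp(T)=-\frac{1-2s}{4}+{\cal O}(T^\kappa),
\label{main}
\end{equation}
with constants $T_0,\kappa>0$.
Thus a single two-level system can add an arbitrarily large entropy to its bath, and the impurity contribution violates the third law.
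We also obtain the crossover function and a parameter-free relation between $\Simp$ and $\chil$.

To our knowledge Eq.~(\ref{main}) is new, but it has precursors.
The closest is Ref.~\onlinecite{massflow}, where the NRG levels were seen to collapse along the critical flow, as expected near an infinitely degenerate Gaussian fixed point.
A free damped particle has $C(T\to0)=(s-1)/2$ \cite{spreng}, an anomaly which disappears once the particle is confined \cite{adamietz}.
Isolating the zero mode is the standard formal method for finite-size scaling above the upper-critical dimension \cite{BZJ,LB}, and it predicts $\chil\propto T^{-1/2}$.
Rigorous results of this type include the critical window of weakly coupled hierarchical $\phi^4$ models \cite{MPS} and bounds for the high-dimensional Ising model \cite{LPS}.
Our use of differential inequalities in the interaction range is modelled on Hutchcroft's treatment of long-range percolation \cite{hutchcroft}.
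The control of higher cumulants by the fourth goes back to Newman \cite{newman}.

We proceed as follows.
Sec.~\ref{sec:obs} defines the model and states the theorem.
Sec.~\ref{sec:map} collects the inequalities supplied by the quantum--classical mapping.
In Sec.~\ref{sec:rg} we construct the zero-temperature renormalization group (RG) flow, and Sec.~\ref{sec:T} completes the proof at finite temperature.
Observables and applications are discussed in Secs.~\ref{sec:res} and \ref{sec:app}.

\section{Model, observables, and scaling}
\label{sec:obs}

\subsection{Spin-boson model}

The unbiased model is
\begin{equation}
{\cal H}=-\frac{\Delta}{2}\sigma_x+\frac{\sigma_z}{2}\sum_i\lambda_i(a_i+a_i^\dagger)+{\cal H}_{\rm b},
\qquad {\cal H}_{\rm b}=\sum_i\omega_i a_i^\dagger a_i ,
\end{equation}
with $\Delta>0$.
We set $k_B$ and the bath cutoff to unity and take
\begin{equation}
J(\omega)=\pi\sum_i\lambda_i^2\delta(\omega-\omega_i)=2\pi\alpha\,j(\omega),\qquad
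j(\omega)=\omega^s[1+{\cal O}(\omega^\vartheta)] .
\label{bath}
\end{equation}
Here $j\geq0$ is bounded and vanishes for $\omega>1$, and $0<\vartheta\leq1$.
Throughout, $0<s<1/2$ and
\begin{equation}
\epsilon=\frac12-s,\qquad A=\frac{\pi\alpha}{2\sin(\pi s/2)} .
\end{equation}

\subsection{Impurity entropy and susceptibility}

Let $\beta=1/T$ and $Z={\rm Tr}\,e^{-\beta{\cal H}}/{\rm Tr}\,e^{-\beta{\cal H}_{\rm b}}$.
The continuum limit of the bath is taken at fixed $T$, so that $Z$ is given by Eq.~(\ref{path}) below.
We study
\begin{equation}
\Simp=(1+T\partial_T)\ln Z,\qquad \Cimp=T\partial_T\Simp,\qquad
\chil=\int_0^\beta d\tau\,\langle\sigma_z(\tau)\sigma_z(0)\rangle .
\end{equation}
The susceptibility increases with $\alpha$.
The critical coupling $\alpha_c$ is defined as the supremum of those $\alpha$ for which $\chil$ stays bounded as $T\to0$.

\subsection{Scaling form}

For real $r$ and $u>0$, put $r_+=\max(r,0)$ and
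\begin{align}
\ZZ(T)&=\left[A(2\pi T)^{s-1}\right]^{1/2}\,
\exp\left[-\GG\left(\frac{r_+}{A(2\pi T)^s}\right)\right]
\int_{-\infty}^{\infty}dm\,\exp\left[-\frac1T\left(\frac r2m^2+\frac{u}{24}m^4\right)\right],
\label{Zscal}\\
\GG(x)&=\lim_{M\to\infty}\left[\sum_{n=1}^M\ln(x+n^s)-\int_0^{M+1/2}dt\,\ln(x+t^s)\right].
\label{Gdef}
\end{align}
Averages with the weight in the $m$ integral are written $\langle\cdot\rangle_0$.

\medskip\noindent
{\bf Theorem.}
{\em Let $0<s<1/2$ and $\Delta>0$. Then $0<\alpha_c<\infty$.
On a neighborhood of $\alpha_c$ there are functions $r(\alpha)$ and $u(\alpha)$ with the following properties.

(a) Both $r/(\alpha_c-\alpha)$ and $u$ lie between positive constants, $r(\alpha_c)=0$, and $u$ is continuous at $\alpha_c$.
For $\alpha<\alpha_c$ one has $1/r=\lim_{T\to0}\chil$.

(b) Fix $Y\geq0$ and $0<\kappa<\kappa_0=\min(\epsilon/50,\vartheta/3)$.
As $T\to0$, uniformly over all $\alpha$ in the neighborhood with $r\geq-YT^{1/2}$,
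\begin{equation}
\Simp=(1+T\partial_T)\ln\ZZ+{\cal O}(T^\kappa),\qquad
\Cimp=T\partial_T(1+T\partial_T)\ln\ZZ+{\cal O}(T^\kappa).
\label{thmS}
\end{equation}

(c) If $|r|\leq YT^{1/2}$, then $T\chil=\langle m^2\rangle_0\,[1+{\cal O}(T^\kappa)]$.}
\medskip

We write $X\lesssim X'$ for $X\leq CX'$, and $X\asymp X'$ if this holds in both directions.
Positive constants $c,C$ may depend on $s$, $j$, $\Delta$, $Y$, and $\kappa$.

Some properties of the scaling form will be needed.
For ${\rm Re}\,x\geq0$ we have $|\partial_t^2\ln(x+t^s)|\leq t^{-2}$.
By the midpoint rule, the limit (\ref{Gdef}) is therefore reached with a uniform error ${\cal O}(1/M)$.
The function $\GG(x)+\frac12\ln(1+x)$ is bounded and analytic for ${\rm Re}\,x>0$, and it vanishes at infinity.
Stirling's formula gives $\GG(0)=\frac s2\ln2\pi$.
For $r\geq-YT^{1/2}$ it follows that
\begin{equation}
\ZZ\asymp\left(\frac{r_++T^s}{r_++T^{1/2}}\right)^{1/2}.
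\label{Zsize}
\end{equation}
Moreover, if $r\geq-Y\beta_0^{-1/2}$, then $\ZZ$ is analytic in the complex disc $|\beta-\beta_0|\leq\beta_0/2$, where its modulus is at most a constant times its value at $\beta_0$.
By Cauchy's estimate, the first two derivatives of $\ln\ZZ$ with respect to $\ln T$ are bounded.

\section{Quantum--classical mapping}
\label{sec:map}

\subsection{Path integral}

Integrating out the bath gives the exact representation \cite{leggett,spohn}
\begin{equation}
Z=\int d\nu(\sigma)\exp\left[\frac12\iint d\tau\,d\tau'\,\sigma(\tau)K(\tau-\tau')\sigma(\tau')\right],
\qquad K(\tau)=\frac\alpha2\int d\omega\,j(\omega)e^{-\omega|\tau|}.
\label{path}
\end{equation}
The paths $\sigma(\tau)=\pm1$ live on a circle of length $L=\beta$, and $\nu$ gives each spin flip the weight $\Delta\,d\tau/2$.
On a circle, every kernel is summed over its periodic images.
Its Fourier coefficients are then the values of $\hat K(p)=\int_{\mathbb R}d\tau\,K(\tau)e^{ip\tau}$ at $p\in2\pi\mathbb Z/L$.
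We have $\hat K(0)=\alpha k_0$ with $k_0=\int d\omega\,j/\omega$, and
\begin{equation}
\Omega(p)\equiv\hat K(0)-\hat K(p)=\alpha\int d\omega\,\frac{j(\omega)}{\omega}\frac{p^2}{\omega^2+p^2}
=A|p|^s[1+{\cal O}(|p|^\vartheta)] .
\label{Omega}
\end{equation}
The integral also shows that $\Omega\asymp\alpha\min(|p|^s,1)$ and $|p\Omega'|+|p^2\Omega''|\lesssim\Omega$.

Let $G(\tau)=\langle\sigma(0)\sigma(\tau)\rangle$ and $\chi=\hat G(0)$.
The joint cumulant of $n$ spins is $U_n$, and $U_n[f]$ is the $n$th cumulant of $\int f\sigma$.

\subsection{Correlation inequalities}

At fixed $L$, the measure in (\ref{path}) is the limit $\delta\to0$ of Ising rings with spacing $\delta$ \cite{spohn}.
These have pair couplings $\delta^2K$ and an additional nearest-neighbor coupling $J_0$, where $\tanh J_0=e^{-\delta\Delta}$.
We always take this limit before $L\to\infty$, so the order of limits questioned in Ref.~\onlinecite{vojta} is never interchanged.

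We use the following known results. Items (i)--(v) hold for any non-negative kernel.

(i) {\em Griffiths and FKG inequalities} \cite{FV}.
Spin correlations are non-negative and increase with every coupling.
If some spins are fixed, the law of the others increases stochastically with the fixed values.

(ii) {\em Signs of cumulants} \cite{shlosman,CJN}.
The function $(-1)^{k-1}U_{2k}$ is non-negative and increases with every coupling.

(iii) {\em Lee--Yang theorem} \cite{newman}.
For bounded $f\geq0$ of bounded support there are $z_n>0$ such that
$\langle e^{z\int f\sigma}\rangle=\prod_n(1+z^2/z_n^2)$.
Thus $|U_{2k}[f]|/(2k)!=k^{-1}\sum_nz_n^{-2k}$, and in particular
\begin{equation}
U_6[f]\leq240\,\big(|U_4[f]|/12\big)^{3/2}.
\label{LY}
\end{equation}

(iv) {\em Simon--Lieb inequality} \cite{simon}.
If a set $\Lambda$ of sites contains $0$ but not $z$, then
$\langle\sigma_0\sigma_z\rangle\leq\sum_{x\in\Lambda,\,y\notin\Lambda}\langle\sigma_0\sigma_x\rangle_\Lambda\tanh(J_{xy})\langle\sigma_y\sigma_z\rangle$.
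Here $\langle\cdot\rangle_\Lambda$ keeps only the couplings inside $\Lambda$.

(v) {\em Random-current bound} \cite{aizenman}.
Let ${\cal C}$ be the cluster of $\tau_1$ in the sum of two independent currents, one with sources $\tau_1,\tau_2$ and one without sources.
Let ${\cal C}'$ be an independent such cluster for $\tau_3,\tau_4$. Then
$|U_4|\leq2G(\tau_1-\tau_2)G(\tau_3-\tau_4)\,P({\cal C}\cap{\cal C}'\neq\emptyset)$, and
$P(t\in{\cal C})=G(\tau_1-t)G(t-\tau_2)/G(\tau_1-\tau_2)$.

(vi) {\em Gaussian domination} \cite{FILS}.
The full kernel $K$ is a positive mixture of exponentials, hence reflection positive on the circle.
For this kernel and $\int f=0$,
\begin{equation}
\big\langle e^{\int f\sigma}\big\rangle\leq\exp\Big[\frac1{2L}\sum_{p\neq0}\frac{|\hat f(p)|^2}{\Omega(p)}\Big].
\end{equation}
In particular $\hat G(p)\leq1/\Omega(p)$ for $p\neq0$.

The usual lattice tree bound deteriorates as $\delta\to0$, but a uniform version follows from (v).
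Divide the circle into blocks $I$ with lengths between $1/2$ and $1$.
The event that ${\cal C}$ meets $I$ does not depend on the bonds inside $I$.
Condition on the parities of both currents, and on their values except on the nearest-neighbor bonds inside $I$.
Each of the latter bonds is then occupied independently, with probability at least $1-\cosh^{-2}J_0=e^{-2\delta\Delta}$.
Hence $P({\cal C}\cap I\neq\emptyset)\leq e^{2\Delta}P(t\in{\cal C})$ for every $t\in I$.
Intersecting clusters meet a common block, so
\begin{equation}
|U_4(\tau_1,\dots,\tau_4)|\leq4e^{4\Delta}\int dt\,\prod_{i=1}^4G(\tau_i-t).
\label{tree}
\end{equation}

\subsection{Self-energy}

For a model with kernel $K$ define $\Sigma(p)=1/\hat G(p)+\hat K(p)$.
An infinitesimal change $\delta K\geq0$ produces
\begin{equation}
\delta G(\tau)=(G*\delta K*G)(\tau)+\frac12\iint dt\,dt'\,\delta K(t-t')\,U_4(0,\tau,t,t').
\label{dG}
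\end{equation}
The first term cancels in $\delta\Sigma$.
Using $U_4\leq0$ and Eq.~(\ref{tree}) for the second, we obtain
\begin{equation}
0\leq\delta\Sigma(0)\lesssim\int d\tau\,\delta K\,(G*G),\qquad
|\delta\Sigma(p)|\leq\frac{\chi^2}{\hat G(p)^2}\,\delta\Sigma(0).
\label{dSigma}
\end{equation}
For the kernel (\ref{path}) and its truncations below, (i) and Eq.~(\ref{dSigma}) imply
\begin{equation}
0\leq-\partial_\alpha(1/\chi)\leq k_0 .
\label{lip}
\end{equation}

Since $\chi\leq2/\Delta$ at $\alpha=0$, we have $\alpha_c\geq\Delta/(2k_0)$.
For an upper bound, take $\alpha<\alpha_c$ and consider $\int d\tau\,(1-|\tau|)_+G(\tau)$.
It is bounded below by a positive constant, because $G\geq e^{-\Delta|\tau|}$ by (i).
Its Fourier series and (vi) bound it above by $\chi/L+C/\alpha$.
Letting $L\to\infty$ shows that $\alpha_c<\infty$.
From now on, constants are uniform for $\alpha_c/2\leq\alpha\leq2\alpha_c$.

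\section{Finite-range RG}
\label{sec:rg}

The kernel is convex for $\tau>0$, with $K''(\rho)\asymp(1+\rho)^{-3-s}$.
We use its P\'olya decomposition into triangles and set
\begin{equation}
K_R(\tau)=\int_0^Rd\rho\,K''(\rho)\,(\rho-|\tau|)_+,\qquad Q_R=K-K_R .
\end{equation}
Both parts are non-negative and have non-negative Fourier transforms, and $K_R$ has range $R$.
A dot denotes $\partial_R$. For $R\geq1$, direct integration gives
\begin{equation}
a_R\equiv\hat Q_R(0)\asymp R^{-s},\quad
\hat Q_R(p)\lesssim\frac{R^{-s}}{1+R^2p^2},\quad
0\leq\dot K_R\lesssim R^{-2-s},\quad
\int d\tau\,|\tau|^kK_R\lesssim R^{k-s}\ \ (k=1,2).
\label{kern}
\end{equation}
Subscripts $R,L$ refer to the model with kernel $K_R$ on a circle of length $L$.
Its running mass is
$r_{R,L}=1/\chi_{R,L}-a_R=\Sigma_{R,L}(0)-\hat K(0)$.

\subsection{Bound on the susceptibility}

Take $\alpha<\alpha_c$ and integrate Eq.~(\ref{dSigma}) from $R$ to $\infty$.
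By (i) and (vi),
\begin{equation}
0\leq\frac1{\chi_{\infty,L}}-r_{R,L}
\lesssim\int Q_R\,(G_{\infty,L}*G_{\infty,L})
\leq\frac{a_R\chi_{\infty,L}^2}{L}+\frac1L\sum_{p\neq0}\frac{\hat Q_R(p)}{\Omega(p)^2}
\lesssim R^{s-1}+o(1)
\label{IR}
\end{equation}
as $L\to\infty$. The last step uses $2s<1$.

Since $R^{s-1}\ll a_R$, we get $\liminf_L1/\chi_{R,L}\geq cR^{-s}$ for $R\geq R_0$, with $R_0$ a large constant.
By Eq.~(\ref{lip}), such a bound persists up to $\alpha=\alpha_c+c_1R^{-s}$ for a small constant $c_1$.
Define $R_*=\infty$ for $\alpha\leq\alpha_c$, and $R_*=[c_1/(\alpha-\alpha_c)]^{1/s}$ otherwise. Then
\begin{equation}
\limsup_{L\to\infty}\chi_{R,L}\lesssim R^s\qquad(R_0\leq R\leq R_*).
\label{apriori}
\end{equation}
All finite values of $R$ below lie in this range.

\subsection{Exponential clustering}
\label{sec:clust}

Apply (iv) with $\Lambda=[-l,l]$.
As $\delta\to0$, the sum of the coefficients on its right-hand side is at most
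\begin{equation}
\varphi(l)=2G(l)+\int_{|\tau|<l}d\tau\int_{|\tau'|>l}d\tau'\,G(\tau)K_R(\tau-\tau'),
\end{equation}
where $G$ may be taken on any sufficiently long circle.
Eqs.~(\ref{kern}) and (\ref{apriori}) give
$\int_0^{l_0}dl\,\varphi\leq\chi\,(1+\int|\tau|K_R)\lesssim R$, uniformly in $l_0$.
Hence $\varphi(l)\leq1/4$ for some $l\lesssim R$.
The same $\Lambda$ works on all circles with $L\geq CR$, and for all smaller $\alpha$.

Fix the spins on an arbitrary set, and let $b(d)$ be the largest possible $|\langle\sigma(\tau)\rangle|$ at distance at least $d$ from that set.
By FKG the extreme case has all fixed spins equal, so that they can be merged into one site.
Then (iv) gives $b(d)\leq\frac12b(d-l-R)$, and so $b(d)\lesssim e^{-cd/R}$.
By monotone coupling, the joint law of $n$ spins at distance at least $d$ depends on the fixed values by at most $n\,b(d)$ in total variation.

This has two consequences.
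First, $n$ points of diameter $d$ can be split into two groups at mutual distance at least $d/n$.
A cumulant is a polynomial in the moments and vanishes for independent groups. Therefore
\begin{equation}
|U_n|\lesssim e^{-cd/R}\qquad(n=2,4,6).
\label{decay}
\end{equation}

Second, circles of lengths $L$ and $L'>L$ can be compared by fixing all spins outside a common arc of length $3L/4$.
Correlations of up to six spins in the central arc of length $L/2$ then agree up to ${\cal O}(e^{-cL/R})$.
Thus $\hat G(p)$ and
\begin{equation}
w=\int d^3\tau\,|U_4(0,\tau_1,\tau_2,\tau_3)|,\qquad v=\int d^5\tau\,U_6(0,\tau_1,\dots,\tau_5)
\end{equation}
converge as $L\to\infty$, with errors ${\cal O}(L^5e^{-cL/R})$.
We label the limits by $R$ alone.
The flow equations pass to the limit in integrated form, by Eq.~(\ref{decay}).

Finally, integrate $\partial_\alpha\ln Z_{R,L}=(L/2\alpha)\int K_RG_{R,L}$ from $\alpha=0$, where $Z=2\cosh(L\Delta/2)$. This gives
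\begin{equation}
\ln Z_{R,L}=-Le_R+{\cal O}(Le^{-cL/R}),
\label{ZR}
\end{equation}
with $e_R$ independent of $L$. There is no constant term.

\subsection{Flow of the mass}

Since $\int G*G=\chi^2$, Eqs.~(\ref{dSigma}) and (\ref{kern}) give
\begin{equation}
0\leq\dot r_R=\dot\Sigma_R(0)\lesssim R^{-2-s}\chi_R^2\lesssim R^{s-2}.
\label{rflow}
\end{equation}
Define $r=r_{R_*}$, understood as a limit if $R_*=\infty$. Then
\begin{equation}
0\leq r-r_R\lesssim R^{s-1}.
\label{rR}
\end{equation}
After enlarging $R_0$, this implies $r_+\leq1/\chi_R\leq r_++a_R$.
For $\alpha<\alpha_c$, Eq.~(\ref{IR}) identifies $r$ with $\lim_{T\to0}1/\chil$.
By Eq.~(\ref{lip}), $r$ is continuous on $\alpha\leq\alpha_c$.
It vanishes at $\alpha_c$, since otherwise Eq.~(\ref{lip}) would keep $\chil$ bounded beyond $\alpha_c$.

Next we show that $-\partial_\alpha r_R\asymp1$ for $R\geq R'$, with $R'$ a large constant.
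The upper bound follows from Eq.~(\ref{lip}).
The derivative $\alpha\partial_\alpha$ corresponds to $\delta K=K_R$.
By (i), replacing this by $K_R-K_{R'}\leq Q_{R'}$ lowers the response of $\chi_R$. Hence
\begin{equation}
-\alpha\partial_\alpha r_R\geq a_{R'}-CX,\qquad X=\int Q_{R'}\,(G_R*G_R).
\end{equation}
For $\alpha\leq\alpha_c$, Eq.~(\ref{IR}) gives $X\lesssim R'^{\,s-1}$.
For larger $\alpha$, drop the $U_4$ term in Eq.~(\ref{dG}) and pass to Fourier space, which gives $\partial_\alpha X\leq2k_0\chi_RX$.
As $\chi_R(\alpha-\alpha_c)\lesssim1$, the bound on $X$ persists.
For $R'$ large, $a_{R'}-CX\geq a_{R'}/2$, as claimed.

Integrating from $\alpha_c$ now shows that $r/(\alpha_c-\alpha)\asymp1$.
For $\alpha>\alpha_c$ we use here that $0\leq-r_{R_*}(\alpha_c)\lesssim R_*^{s-1}\lesssim\alpha-\alpha_c$.

\subsection{Flow of the quartic coupling}

Let $u_R=w_R/\chi_R^4$.
The tree bound gives $u_R\lesssim1$, so $w_R\lesssim R^{4s}$.
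We must exclude $u_R\to0$, which would change the coefficient in Eq.~(\ref{main}).
By (i) and (ii), $\chi_R$ and $w_R$ are at least their free-spin values $2/\Delta$ and $24/\Delta^3$.
In particular $u_{R_0}\geq c$.

Put $\ell=C_1R\ln R$ with $C_1$ large.
By Eq.~(\ref{decay}), configurations of diameter above $\ell$ contribute at most $1$ to $v_R$.
Let $f$ be the indicator of an interval of length $2\ell$.
The signs in (ii) give $|U_4[f]|\leq2\ell w_R$ and $U_6[f]\geq\ell(v_R-1)$.
Eq.~(\ref{LY}) then yields
\begin{equation}
v_R\lesssim\ell^{1/2}w_R^{3/2}.
\label{six}
\end{equation}

The four-point analogue of Eq.~(\ref{dG}) is
\begin{equation}
\dot U_4(\tau_1,\dots,\tau_4)=\iint dt\,dt'\,\dot K_R(t-t')
\Big[\tfrac12U_6(\tau_1,\dots,\tau_4,t,t')+\sum_iG(\tau_i-t)\,U_4(t',\{\tau_k\}_{k\neq i})\Big].
\end{equation}
We integrate over three times and use $\dot\chi_R/\chi_R^2=\int\dot K_R-\dot r_R$.
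The terms containing $\int\dot K_R$ cancel in $\ln u_R$, leaving
\begin{equation}
|\partial_R\ln u_R|\leq4\chi_R\dot r_R+\frac{v_R}{2w_R}\sup\dot K_R
\lesssim R^{-1-\epsilon}(\ln R)^{1/2}.
\end{equation}
The right-hand side is integrable. With $u=u_{R_*}$ we conclude that
\begin{equation}
u\asymp1,\qquad u_R=u\,[1+{\cal O}(R^{-\epsilon/2})].
\label{uR}
\end{equation}
Each $u_R$ is continuous in $\alpha$, so $u$ is continuous at $\alpha_c$.
This proves part (a).

\subsection{Frequency dependence}

With $D_R(p)=\Sigma_R(p)-\Sigma_R(0)$, the definitions give
\begin{equation}
1/\hat G_R(p)=r_R+\Omega(p)+\hat Q_R(p)+D_R(p).
\label{Ginv}
\end{equation}
We claim that, for small $|p|$,
\begin{equation}
|D_R(p)|\lesssim|p|^\epsilon\,(r_++|p|^s)\qquad\text{if }\ |p|^{-1+\epsilon}\leq R\leq|p|^{-1-\epsilon}.
\label{D}
\end{equation}

Start at $R_1=|p|^{-1+\epsilon}$.
By Eq.~(\ref{decay}), $0\leq1-\hat G_{R_1}(p)/\chi_{R_1}\lesssim(pR_1\ln R_1)^2\ll1$.
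Also $\hat K_{R_1}(0)-\hat K_{R_1}(p)\lesssim p^2R_1^{2-s}$.
Thus $|D_{R_1}|\lesssim(pR_1\ln R_1)^2(r_++R_1^{-s})$, which satisfies Eq.~(\ref{D}).

Now increase the range $\rho$ from $R_1$ to $R$.
As long as $|D_\rho|\leq r_++|p|^s$, Eq.~(\ref{Ginv}) gives $\chi_\rho/\hat G_\rho(p)\lesssim1+|\rho p|^s$.
By Eqs.~(\ref{dSigma}) and (\ref{rflow}), the accumulated change of $D_\rho$ is at most a constant times
\begin{equation}
\int_{R_1}^Rd\rho\,(1+|\rho p|^{2s})\rho^{s-2}\lesssim R_1^{s-1}+|Rp|^{2s}|p|^{1-s}\lesssim|p|^{s+\epsilon}.
\end{equation}
Here we used $1-s=s+2\epsilon$.
The provisional bound on $D_\rho$ is therefore never saturated, and Eq.~(\ref{D}) follows.

\section{Finite temperatures}
\label{sec:T}

Fix a large $\beta_0$ and a coupling with $r\geq-Y\beta_0^{-1/2}$.
We stop the flow slightly before the thermal scale, at
\begin{equation}
R=\beta_0/N,\qquad N=\beta_0^{\epsilon/10}.
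\end{equation}
This is allowed because $R_*\gtrsim\beta_0^{1/(2s)}$ by part (a).
We keep $R$ fixed while $\beta$ varies in $[\beta_0/2,3\beta_0/2]$, so that $\beta^{-\epsilon}\asymp N^{-10}$.

By Sec.~\ref{sec:clust}, finite-size errors of the truncated model are smaller than any power of $1/\beta$.
We absorb them in the other errors, and write $a,Q,\chi,\hat G,w,v$ without subscripts.

Let $\phi$ be a centered Gaussian field on the circle with covariance $Q$, and let $\EE$ denote its expectation.
A Hubbard--Stratonovich transformation gives
\begin{equation}
Z=Z_{R,\beta}\;\EE\,e^{W(\phi)},\qquad
W(\phi)=\ln\big\langle e^{\int\phi\sigma}\big\rangle_{R,\beta}\equiv\tfrac12U_2[\phi]+V(\phi).
\label{HS}
\end{equation}
Write $\phi=h+\psi$, where $h$ is the mean over the circle.
The two parts are independent, and $h$ has variance $a/\beta$.
We measure fields in units of $h_0=R^{-s}\beta^{-1/4}$, for which $\beta wh_0^4\lesssim1$.

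\subsection{Non-zero modes}

The quadratic part of $W$ produces the factor
${\cal D}=\prod_{p\neq0}[1-\hat Q(p)\hat G(p)]^{-1/2}$.
There are ${\cal O}(N^3)$ frequencies with $0<|p|\leq N^2/R$, and Eq.~(\ref{D}) applies to all of them.
Moreover $|r_R-r_+|\lesssim\beta^{-1/2}\lesssim N^{-10}\Omega(p)$.
For these frequencies Eq.~(\ref{Ginv}) gives
\begin{equation}
1-\hat Q\hat G=\frac{r_++\Omega}{r_++\Omega+\hat Q}\,[1+{\cal O}(N^{-8})].
\end{equation}
For larger $|p|$, both $\hat Q\hat G$ and $\hat Q/\Omega$ are ${\cal O}(R^{-2}p^{-2})$, which sums to ${\cal O}(1/N)$.
Hence all factors are positive, and
\begin{equation}
{\cal D}=[1+{\cal O}(N^{-1})]\prod_{p\neq0}\left(\frac{r_++\Omega+\hat Q}{r_++\Omega}\right)^{1/2}.
\label{det}
\end{equation}
The corresponding reweighted Gaussian law of $\psi$ has mode variances
$\hat Q/(1-\hat Q\hat G)\lesssim\hat Q+\hat Q^2/\Omega$.
We call its expectation $\EE_1$.

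We also need the exact law of $\phi$, reweighted by $e^{W}$, with expectation $\EE_*$.
Completing the square shows that under this law
\begin{equation}
\phi=Q*\sigma+\phi',
\label{shift}
\end{equation}
where $\sigma$ is drawn from the full model and $\phi'$ is an independent Gaussian field with covariance $Q$.
By (vi), exponential moments of $\psi$ are then bounded by those of a Gaussian field with mode variances $\hat Q+\hat Q^2/\Omega\lesssim N^sR^{-2-s}p^{-2}$.

Now $\beta^{-1}\sum_{p\neq0}|e^{ip\tau}-1|^2/p^2\leq|\tau|$, and $N^sR^{-2-s}\beta\asymp N^{-8}h_0^2$.
Under either $\EE_1$ or $\EE_*$, the fourth moment of $\psi(\beta t)-\psi(\beta t')$ is therefore at most $CN^{-16}h_0^4|t-t'|^2$.
Since $\int\psi=0$, Kolmogorov's continuity estimate bounds the fourth moment of $\|\psi\|_\infty$ by $CN^{-16}h_0^4$.
Thus the event
\begin{equation}
{\cal E}=\{\|\psi\|_\infty\leq h_0/N\}
\end{equation}
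has probability $1-{\cal O}(N^{-12})$ under both laws.
Its probability under the exact law is $\EE[e^W1_{\cal E}]/\EE\,e^W$, so
\begin{equation}
\EE\,e^{W}=[1+{\cal O}(N^{-12})]\;{\cal D}\,\sqrt{\frac{\beta}{2\pi a}}\int dh\;e^{-\beta(1/a-\chi)h^2/2}\;
\EE_1\big[e^{V(h+\psi)}1_{\cal E}\big].
\label{restr}
\end{equation}

\subsection{Zero mode}
\label{sec:zero}

By (ii), $|U_{2k}[\phi]|\leq\|\phi\|_\infty^{2k}\,|U_{2k}[1]|$ even if $\phi$ changes sign.
The zeros in (iii) for $f=1$ obey $\sum_nz_n^{-6}=\beta v/240$.
If $\beta v\|\phi\|_\infty^6\leq1$, then $\|\phi\|_\infty\leq z_n/2$ for all $n$.
The cumulant series then converges geometrically, and
\begin{equation}
\big|V(\phi)-U_4[\phi]/24\big|\lesssim\beta v\|\phi\|_\infty^6 .
\label{rem}
\end{equation}

Set $h_1=N^{1/30}h_0$. Since $(\ell/\beta)^{1/2}\lesssim N^{-2/5}$, Eq.~(\ref{six}) gives
\begin{equation}
\beta vh_1^6\lesssim N^{-1/3}\beta wh_1^4\lesssim N^{-1/5}.
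\label{rem2}
\end{equation}
On ${\cal E}$ and for $|h|\leq h_1$, we also have $U_4[\phi]=-\beta w[h^4+{\cal O}(h_1^4/N)]$. Hence
\begin{equation}
V(\phi)=-\beta wh^4/24+{\cal O}(N^{-1/5})\qquad(|h|\leq h_1).
\label{small}
\end{equation}

For $|h|>h_1$ on ${\cal E}$, the field $\phi$ has a constant sign.
By (iii), $V(t\phi)=\sum_n[\ln(1+t^2x_n)-t^2x_n]$ with $x_n>0$.
Therefore $V(t\phi)/t^2$ decreases with $t>0$.
At $t=h_1/|h|$, Eqs.~(\ref{rem}) and (\ref{rem2}) give $V(t\phi)=-\beta wh_1^4[1+o(1)]/24$, and so
\begin{equation}
V(\phi)\leq-\beta wh_1^2h^2/48\qquad(|h|>h_1).
\label{large}
\end{equation}
The function $-\beta wh^4/24$ obeys the same bound.

Substitute $m=(\chi/a)^{1/2}h$ and $m_1=(\chi/a)^{1/2}h_1$.
Since $1/a-\chi=\chi r_R/a$, the exponent for $|m|\leq m_1$ becomes
$-\beta(r_Rm^2/2+\tilde um^4/24)$, with $\tilde u=(a\chi)^2u_R$.
For $|m|>m_1$ it is at most $-\beta\lambda m^2$, where
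\begin{equation}
\lambda=r_R/2+\tilde um_1^2/48,\qquad m_1^2\asymp a\chi\,N^{1/15}\beta^{-1/2}.
\end{equation}
If $r_R\leq a$, then $a\chi\asymp1$ and $r_R\geq-C\beta^{-1/2}$.
If $r_R>a$, then $\chi r_R\geq1/2$.
In both cases $\lambda\gtrsim r_++\beta^{-1/2}$ and $\beta\lambda m_1^2\gtrsim N^{1/15}$.
The full quartic integral is of order $[\beta(r_++\beta^{-1/2})]^{-1/2}$.
Relative to it, the tails are therefore ${\cal O}(e^{-cN^{1/15}})$.

It remains to replace $(r_R,\tilde u)$ by $(r,u)$.
Eqs.~(\ref{rR}) and (\ref{uR}), together with $1-a\chi=\chi r_R$, give
\begin{equation}
\beta^{1/2}|r_R-r|\lesssim N^{-9},\qquad|\tilde u-u|\lesssim N^{-4}(1+\beta^{1/2}r_+).
\end{equation}
Along the segment joining the two parameter pairs, $\beta\langle m^2\rangle_0\lesssim\beta^{1/2}$ and $\beta\langle m^4\rangle_0\lesssim1/(1+\beta r_+^2)$.
For bounded $\beta^{1/2}r$ this follows by rescaling $m$, and otherwise by comparison with the Gaussian weight.
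The replacement thus costs a factor $1+{\cal O}(N^{-4})$.
Using $1/\chi=(r_++a)[1+{\cal O}(N^{-10})]$, we arrive at
\begin{equation}
\EE\,e^{W}=[1+{\cal O}(N^{-1/5})]\;{\cal D}\,\sqrt{\frac{\beta(r_++a)}{2\pi}}\int dm\,e^{-\beta(rm^2/2+um^4/24)} .
\label{zero}
\end{equation}

\subsection{Determinant}

Let $B=r_++\hat K(0)$.
The product in Eq.~(\ref{det}) equals $\exp\frac12\sum_{p\neq0}(f_2-f_1)$, with
\begin{equation}
f_1(p)=\ln\frac{r_++\Omega(p)}{B},\qquad f_2(p)=\ln\Big[1-\frac{\hat K_R(p)}{B}\Big].
\end{equation}
Both functions are ${\cal O}(p^{-2})$ at infinity.
Their integrals $I_k=\int dp\,f_k/2\pi$ do not depend on $\beta$.

In the strip $|{\rm Im}\,p|\leq c/R$, Eq.~(\ref{kern}) gives $|\hat K_R(p)|\leq\hat K_R(0)+a/2\leq B-a/2$.
Hence $f_2$ is analytic there, with $|f_2|\leq2|\hat K_R|/a\lesssim R^s/(1+|p|^2)$.
Poisson summation yields
\begin{equation}
\sum_{p\neq0}f_2=\beta I_2-\ln\frac{r_++a}{B}+{\cal O}(\beta R^se^{-cN}).
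\end{equation}

For $f_1$ we have $|f_1''|\lesssim p^{-2}$.
The sum over $p=2\pi nT$ with $|n|>M$ thus equals the corresponding midpoint integral up to ${\cal O}(1/M)$.
In the remaining sum and integral, we may replace $\Omega$ by $A|p|^s$ at a cost ${\cal O}(M^{1+\vartheta}T^\vartheta)$.
Choosing $M\asymp\beta^{\vartheta/3}$ and comparing with Eq.~(\ref{Gdef}) gives
\begin{equation}
\sum_{p\neq0}f_1=\beta I_1+2\GG\left(\frac{r_+}{A(2\pi T)^s}\right)-\ln\frac{A(2\pi T)^s}{B}+{\cal O}(T^{\vartheta/3}).
\end{equation}

Insert both sums into Eq.~(\ref{zero}). The quantities $B$ and $r_++a$ cancel.
With Eqs.~(\ref{ZR}) and (\ref{HS}) we obtain
\begin{equation}
Z=e^{-\beta E}\,\ZZ\;[1+{\cal O}(\beta_0^{-\kappa_0})]\qquad(\beta_0/2\leq\beta\leq3\beta_0/2),
\label{Zfinal}
\end{equation}
where $E=e_R+(I_1-I_2)/2$ is constant on this interval.

\subsection{Temperature derivatives}

To obtain $\Simp$ and $\Cimp$ we must differentiate the error in Eq.~(\ref{Zfinal}).
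We do so by replacing the bath with a small number of oscillators and continuing to complex $\beta$.

Rescale $\tau=\beta t$ in Eq.~(\ref{path}).
A path with $n_{\rm f}$ flips acquires the factor $\beta^{n_{\rm f}}$, and the periodic kernel becomes
\begin{equation}
k_\beta(t)=\frac{\alpha\beta}{2}\int d\mu(\omega)\,F(\beta\omega,t),\qquad
F(z,t)=z\,\frac{e^{-zt}+e^{-z(1-t)}}{1-e^{-z}},\qquad 0\leq t\leq1 .
\end{equation}
Here $d\mu=j(\omega)\,d\omega/\omega$ is a finite measure.
Uniformly in $t$, the function $F$ is analytic and ${\cal O}(1+|z|)$ near $z=0$ and in the sector $|\arg z|\leq\pi/3$.

Choose a dyadic $\omega_0\asymp\beta_0^{-20}$, and move the mass of $\mu$ in $(0,\omega_0]$ to the point $\omega_0$.
On each remaining dyadic interval $[\omega,2\omega]$, replace $\mu$ by its Gaussian quadrature rule with $q$ nodes, whose weights are positive.
The integrand is analytic in the disc of radius $\omega$ about the midpoint, so the quadrature error decreases geometrically with $q$.
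For $q=\lceil C\ln\beta_0\rceil$, the kernel $k_\beta$ and its first two $\beta$ derivatives are reproduced up to ${\cal O}(\beta_0^{-18})$.

The new measure describes a bath of $n_{\rm b}\lesssim\ln^2\beta_0$ oscillators, with Hamiltonian ${\cal H}'$ and impurity partition function $Z'$.
Path weights in the two models differ by factors $1+{\cal O}(\beta_0^{-18})$.
The first two derivatives of $\ln Z$ are means and variances of derivatives of the logarithmic path weight.
These have second moments ${\cal O}(\beta_0^2)$, because $|\partial_\beta k_\beta|+|\partial_\beta^2k_\beta|\lesssim\beta_0$ and $\langle2^{n_{\rm f}}\rangle=Z(2\Delta)/Z(\Delta)\leq e^{C\beta}$.
Thus $\ln Z-\ln Z'$ and its first two derivatives are ${\cal O}(\beta_0^{-10})$.

The function $Z'(\beta)={\rm Tr}\,e^{-\beta{\cal H}'}\prod_i(1-e^{-\beta\omega_i})$ is analytic for ${\rm Re}\,\beta>0$.
The modulus of the trace is at most its value at ${\rm Re}\,\beta$. Also
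$|1-e^{-\beta\omega}|\leq(|\beta|/{\rm Re}\,\beta)(1-e^{-\omega\,{\rm Re}\,\beta})$.
In the disc $|\beta-\beta_0|\leq\beta_0/2$ we therefore have $|Z'(\beta)|\leq2^{n_{\rm b}}Z'({\rm Re}\,\beta)$.
Regarding $\ZZ$ as a function of $\beta$, define
\begin{equation}
\xi(\beta)=\big[e^{\beta E}Z'(\beta)-\ZZ(\beta)\big]/\ZZ(\beta_0).
\end{equation}
By Eq.~(\ref{Zfinal}), $\xi$ is ${\cal O}(\beta_0^{-\kappa_0})$ on the real diameter and at most $e^{C\ln^2\beta_0}$ in modulus on the whole disc.

Its Taylor polynomial of degree $d=\lceil C'\ln^2\beta_0\rceil$ approximates it within $1/\beta_0$ on the disc of half the radius.
Apply Markov's polynomial inequality on the real diameter of this smaller disc, and Cauchy's estimate to the remainder. The result is
\begin{equation}
\beta_0|\xi'(\beta_0)|+\beta_0^2|\xi''(\beta_0)|\lesssim d^4\beta_0^{-\kappa_0}\lesssim\beta_0^{-\kappa}.
\end{equation}
Hence $\ln Z+\beta E-\ln\ZZ$ and its first two derivatives with respect to $\ln\beta$ are ${\cal O}(\beta_0^{-\kappa})$ at $\beta_0$.
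The term $\beta E$ does not contribute to $\Simp$ or $\Cimp$.
This proves part (b).

\subsection{Susceptibility}

Eq.~(\ref{shift}) gives the exact relation $\EE_*h^2=Ta(1+a\chil)$.
Together with $U_4\leq0$ it also gives $\EE_*h^4\leq3(\EE_*h^2)^2$.
By the Cauchy--Schwarz inequality, the complement of ${\cal E}$ then contributes a fraction ${\cal O}(N^{-6})$ of $\EE_*h^2$.

On ${\cal E}$, the estimates of Sec.~\ref{sec:zero} apply with an extra factor $h^2$ in the integrand.
They yield $\EE_*h^2=(a/\chi)\langle m^2\rangle_0[1+{\cal O}(N^{-1/5})]$.
For $|r|\leq YT^{1/2}$ we have $a\chi=1+{\cal O}(T^\epsilon)$, $\langle m^2\rangle_0\asymp T^{1/2}$, and $1/a\lesssim T^{-s}$.
Solving for $\chil$ proves part (c) and completes the proof of the theorem.

\section{Results for observables}
\label{sec:res}

\subsection{Critical coupling}

At $r=0$ the scaling form reduces to
\begin{equation}
\ZZ=\Gamma(\tfrac14)\left(\frac{A}{8\pi}\right)^{1/2}\left(\frac{24}{u}\right)^{1/4}T^{-(1-2s)/4}.
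\end{equation}
Eq.~(\ref{thmS}) then gives Eq.~(\ref{main}).
The limiting specific heat is the sum of $(s-1)/2$, the value for a free damped particle \cite{spreng}, and $1/4$, the classical equipartition value for a quartic potential.

For the susceptibility we find
\begin{equation}
\chil=\frac{\Gamma(\frac34)}{\Gamma(\frac14)}\left(\frac{24}{uT}\right)^{1/2}[1+{\cal O}(T^\kappa)].
\end{equation}
This proves the exponent found numerically in Refs.~\onlinecite{winter,massflow} and excludes the law $\chil\propto T^{-s}$ of Refs.~\onlinecite{vojta,kirchner}.
Eliminating the non-universal coupling $u$ leaves a relation without adjustable parameters,
\begin{equation}
\Simp=\frac12\ln\left[\frac{\Gamma(\frac14)^3}{8\pi\,\Gamma(\frac34)}\,A\,T^s\chil\right]-\frac{1-2s}{4}+{\cal O}(T^\kappa).
\label{relation}
\end{equation}

\subsection{Finite-temperature crossovers}

In the region $r\geq-YT^{1/2}$, Eqs.~(\ref{thmS}) and (\ref{Zsize}) imply
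\begin{equation}
\Simp=\frac12\ln\frac{r_++T^s}{r_++T^{1/2}}+{\cal O}(1).
\end{equation}
The logarithm in Eq.~(\ref{main}) is thus present throughout the quantum-critical region $|r|\lesssim T^{1/2}$, on both sides of $\alpha_c$.

On the delocalized side there are two crossover scales.
Upon cooling, the entropy follows the critical logarithm down to $T\asymp r^2$.
It then falls as $\frac12\ln(T^s/r)$ until $T\asymp r^{1/s}$, and it vanishes as $T\to0$.
The height of the resulting low-temperature maximum diverges at the transition,
\begin{equation}
\Simp^{\rm max}=\Big(\frac12-s\Big)\ln\frac1{\alpha_c-\alpha}+{\cal O}(1).
\label{peak}
\end{equation}

\section{Applications}
\label{sec:app}

Eqs.~(\ref{main}) and (\ref{peak}) show that for sub-ohmic baths $\Simp$ has no upper bound in terms of the number of impurity states.
The entropy of the reduced spin state cannot exceed $\ln2$, so the excess resides in the bath.
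There is no conflict with the established $g$ theorems, which concern a conformal one-dimensional host \cite{FK} or a circular defect in a conformal bulk \cite{CKR}.
The opposite possibility, an unbounded loss of entropy, has recently been examined for conformal hosts \cite{lose}.

The bath (\ref{bath}) may contain an ohmic term in addition to the sub-ohmic one.
The theorem therefore covers the spin-boson Hamiltonian obtained by bosonizing the Ising-symmetric Bose-Fermi Kondo model, when both couplings are tuned in proportion.

Finally, Eq.~(\ref{relation}) is an exact benchmark for impurity solvers.
The mass-flow error of standard NRG adds a term of order $T^s$ to $r$ \cite{massflow}.
Inserted in Eq.~(\ref{Zsize}), such a term removes the divergence, which suggests that uncorrected NRG will miss it.

\section{Summary}

We have derived the thermodynamics of the sub-ohmic spin-boson transition for $0<s<1/2$, at arbitrary tunneling.
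The quartic coupling flows to a strictly positive value and confines the zero-frequency mode only weakly.
As a result the impurity entropy diverges logarithmically with the universal coefficient $(1-2s)/4$, and no finite $g$ can be assigned to the critical point from its thermal entropy.

The proof does not cover $s\geq1/2$, or the localized side at $T\ll r^2$.
The error exponent $\kappa$ has not been optimized, and the constants in the error terms have not been evaluated.
It would be interesting to determine how the finite entropy seen numerically for $s>1/2$ behaves as $s\to1/2^+$.

\end{document}
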